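\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathbb L}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Riemann--Roch for singular complex spaces\\ in Bott--Chern homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Riemann--Roch theorem of Baum, Fulton and MacPherson in
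Bott--Chern homology for all compact complex spaces, and we show that the
Todd class of a compact local complete intersection is given by its tangent
complex. Neither a K\"ahler metric nor an embedding into a manifold is assumed.
\end{abstract}

\section{Introduction}
By a \emph{space} we mean a compact complex analytic space, not necessarily
reduced, and by a \emph{manifold} a smooth space. Let $G(X)$ be the
Grothendieck group of coherent sheaves on $X$, with push-forward
$f_*[F]=\sum(-1)^i[R^if_*F]$.

For a connected manifold $M$ of dimension $n$, let
$B_p(M)=H^{n-p,n-p}_{BC}(M,\R)$ be the group of closed real forms of type
$(n-p,n-p)$ modulo the image of $i\partial\bar\partial$. For a general
manifold we take the sum over its components. These groups can be computed
with currents, so they are covariant. For a space $X$ we put
\[
B_p(X)=\colim_{M\to X}B_p(M),\qquad B(X)=\bigoplus_pB_p(X),
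\]
where $M$ runs through the manifolds over $X$. Push-forward gives natural maps
\begin{equation}\label{real}
B_p(X)\to H^{BC}_{p,p}(X,\R),\qquad B_p(X)\to H_{2p}(X,\R).
\end{equation}
Here the Bott--Chern homology $H^{BC}_{p,p}(X,\R)$ is the group of closed real
currents of bidimension $(p,p)$ on $X_{\rm red}$ modulo the image of
$i\partial\bar\partial$. We prove all identities in $B(X)$, so that they hold
in both targets of \eqref{real}.

An irreducible reduced subspace $V\subset X$ has a class $[V]\in B(X)$,
represented by $1$ on any resolution of $V$. If $X$ has pure dimension, then
$[X]$ is the sum of the classes of its components with their multiplicities.
A characteristic class $c$ of a perfect complex $P$ on $X$ acts on $B(X)$: for
$g:M\to X$ one sets $c(P)\cap g_*\alpha=g_*(c(Lg^*P)\,\alpha)$.

\begin{theorem}\label{main1}
There is a unique family of homomorphisms $\tau:G(X)\to B(X)$, defined for all
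spaces $X$, such that
\begin{enumerate}
\item $\tau f_*=f_*\tau$ for every holomorphic map $f$;
\item $\tau(E)=\ch(E)\td(T_M)$ for every vector bundle $E$ on a manifold $M$.
\end{enumerate}
It has the following further properties:
\begin{enumerate}
\item[3.] $\tau(P\otimes^LF)=\ch(P)\cap\tau(F)$ for every perfect complex $P$;
\item[4.] if the support of $F$ has dimension $n$, then
$\tau(F)=\sum m_V[V]$ plus terms of dimension $<n$, where $m_V$ is the
multiplicity of $F$ along the $n$-dimensional component $V$ of its support.
\end{enumerate}
\end{theorem}

Now let $X$ be a local complete intersection. Its cotangent complex $\LL_X$ is
perfect: in a local embedding $X\subset V$ with normal bundle $N$ it is
$[N^\vee\to\Omega_V|_X]$. It equals $\Omega_X$ if $X$ is reduced. We write
$\td(T_X)$ for the multiplicative class of $\LL_X$ belonging to the series
$x/(e^x-1)$.

\begin{theorem}\label{main2}
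If the space $X$ is a local complete intersection of pure dimension, then
\[
\tau(\OO_X)=\td(T_X)\cap[X].
\]
\end{theorem}

The Riemann--Roch theorem for singular quasi-projective varieties is due to
Baum, Fulton and MacPherson \cite{bfm}, and Fulton and Gillet \cite{fg}
extended it to all algebraic varieties. For singular complex spaces, Levy
\cite{levy} proved a version with values in topological $K$-homology. The
finer versions are known for manifolds: in Hodge cohomology \cite{ott}, in
rational Deligne cohomology for projective morphisms \cite{grivaux}, and in
Bott--Chern cohomology by Bismut, Shen and Wei \cite{bsw}, following
\cite{bismut}. Theorem \ref{main1} extends the last result to singular spaces.

The problem of freeing the formula for local complete intersections from
projectivity hypotheses goes back to \cite[XIV]{sga6}. For algebraic varieties
the embedding can be dispensed with by work of Khan \cite{khan}. For complex
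spaces without an embedding, Theorem \ref{main2} is, as far as we know, new
even in ordinary homology.

We deduce Theorem \ref{main1} from \cite{bsw} by descent, the method of
\cite{fg} and \cite{gillet}. As in \cite{geisser}, we work with abstract
blow-up squares instead of a localization sequence; this is necessary here
because coherent analytic sheaves need not extend from an open subset.
Theorem \ref{main2} needs a different argument, since there is no ambient
manifold to deform to a normal cone. We use the involution of $X\times X$, as
Nori \cite{nori} did for smooth varieties, and the derived powers of the ideal
of the diagonal.

The two theorems combine to the following formula, in which $\tau$ no longer
appears.

\begin{corollary}\label{grr}
Let $X$ be as in Theorem \ref{main2}, let $P$ be a perfect complex on $X$, and
let $f:X\to Y$ be a holomorphic map to a manifold. Let $g_a:M_a\to X$ be
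resolutions of the reduced irreducible components of $X$, and let $m_a$ be their
multiplicities. Then, in the Bott--Chern cohomology of $Y$,
\[
\ch(Rf_*P)\td(T_Y)=\sum_a m_a\,(fg_a)_*\big(\ch(Lg_a^*P)\cdot g_a^*\td(T_X)\big).
\]
\end{corollary}

Compactness is used throughout, and we make no claim about non-compact spaces.

\section{Coherent sheaves and Bott--Chern classes}
We use the standard theory of coherent analytic sheaves \cite{bs}, in
particular Grauert's coherence theorem, the K\"unneth formula for proper maps,
and the relative Serre theorems for projective maps. We also use Hironaka's
resolution of singularities and of indeterminacies, see \cite{wlod}.

Let $Z\subset X$ be a closed subspace. By compactness, a coherent sheaf
supported in $Z$ is killed by a power of the ideal of $Z$. By d\'evissage, the
Grothendieck group of such sheaves is $G(Z)$. Thus a complex $C$ with bounded
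coherent cohomology supported in $Z$ has an Euler characteristic
$\chi_Z(C)\in G(Z)$, and $G(X_{\rm red})=G(X)$.

On a manifold every coherent sheaf is a perfect complex, so $G(M)$ is a ring
with pull-backs. The groups $B(M)$ also form a ring with pull-backs, and the
projection formula holds in both theories. Our analytic input is the following.

\begin{theorem}[Bismut--Shen--Wei \cite{bsw}]\label{bsw}
For manifolds $M$ there are ring homomorphisms $\ch:G(M)\to B(M)$ which commute
with pull-backs and are given by Chern--Weil forms on vector bundles. The maps
$x\mapsto\ch(x)\td(T_M)$ commute with push-forward along all holomorphic maps
of manifolds.
\end{theorem}

Let $\ch_m$ be the component of $\ch$ of type $(m,m)$. The multiplicative class
of a power series $a_0\exp(\sum_{m\ge1}a_mx^m)$, with $a_0$ invertible, is
\[
P\mapsto a_0^{\operatorname{rk}P}\exp\Big(\sum_{m\geq 1}m!\,a_m\ch_m(P)\Big).
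\]
By the projection formula, these classes act on $B(X)$ as described in the
introduction. We write $\psi^k$ for the operation which multiplies a class of
type $(m,m)$ by $k^m$.

\begin{lemma}\label{gen}
Let $F$ be a coherent sheaf on $X$ whose support has dimension $n$. Modulo
classes of sheaves with support of smaller dimension,
$[F]=\sum_Vg_{V*}[E_V]$. Here $V$ runs through the $n$-dimensional components
of the support, $g_V:M_V\to V$ is a resolution, and $E_V$ is a vector bundle of
rank $m_V$. In particular, $G(X)$ is generated by push-forwards of vector
bundles on manifolds.
\end{lemma}

\begin{proof}
Filter $F$ by the powers of the ideal of its reduced support, and restrict the
graded pieces to the components. This reduces us to a sheaf $F$ on an
irreducible reduced space $V$. By \cite{riem} there is a resolution $g$ such that
$E=g^*F/\text{torsion}$ is locally free. The map $F\to Rg_*E$ is an isomorphism
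outside a proper closed subspace of $V$.
\end{proof}

For a perfect complex $P$, let $\Sym^iP$ be its derived symmetric power. The
proof of the next lemma follows Grivaux's argument for the uniqueness of Chern
classes \cite{grivaux}.

\begin{lemma}\label{sym}
For a perfect complex $P$ on a manifold $M$,
\[
\sum_{i\ge0}t^i\ch(\Sym^iP)=\exp\Big(\sum_{k\ge1}\frac{t^k}{k}\psi^k\ch(P)\Big).
\]
In other words, the left side is the multiplicative class of $(1-te^x)^{-1}$.
\end{lemma}

\begin{proof}
Let $\delta(P)\in B(M)[[t]]^\times$ be the quotient of the two sides. If
$P'\to P\to P''$ is a triangle, then $\Sym^iP$ has a filtration with graded
pieces $\Sym^aP'\otimes^L\Sym^{i-a}P''$. Hence $\delta$ is a homomorphism on
$G(M)$. It commutes with pull-backs and is $1$ on vector bundles. Tensoring $P$
with a line bundle $L$ replaces $t$ by $te^{c_1(L)}$ on both sides, so
$\delta(P)=1$ implies $\delta(L\otimes P)=1$.

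We show $\delta(F)=1$ for coherent sheaves $F$ by induction on $\dim M$. For a
modification $b:M'\to M$ we have $b_*b^*=1$ on $B(M)$, so we may pull back along
$b$. For suitable $b$, the class $b^*[F]$ is the sum of the class of a vector
bundle and of a class supported on a simple normal crossing divisor. By
d\'evissage it suffices to treat $i_*F$, where $i:D\to M$ is a smooth divisor and
$F$ is a coherent sheaf on $D$.

Let $\widetilde M$ be the blow-up of $M\times\PP^1$ along $D\times\infty$. Let
$y\in G(\widetilde M)$ be the class of the pull-back of $F$ to the strict
transform of $D\times\PP^1$. Its restriction to the fiber over $0$ is $i_*F$.
The fiber over $\infty$ consists of a copy of $M$, on which $y$ vanishes, and a
$\PP^1$-bundle $p:D'\to D$. On $D'$ the class $y$ is $p^*F-L\otimes p^*F$, where
$L$ is the ideal sheaf of a section. By induction, $\delta(y)-1$ restricts to
zero on both components. The two fibers have the same Bott--Chern class by the
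Poincar\'e--Lelong formula. Multiplying $\delta(y)-1$ by this class and pushing
forward to $M$, we get $\delta(i_*F)-1=0$.
\end{proof}

Finally we recall the derived Rees algebra \cite{hekking}, \cite{mao}. To a
commutative $\C$-algebra $A$ with an ideal $I$ it attaches, functorially, a
graded simplicial $\C[u]$-algebra $R(A,I)=\bigoplus_{i\in\mathbb Z}R^i$, with
$u$ of degree $-1$. It has the following properties.
\begin{enumerate}
\item[(R1)] $R^i\simeq A$ for $i\le0$. For $i\ge0$, the cone of
$u:R^{i+1}\to R^i$ is $\Sym^i_{A/I}(\LL_{(A/I)/A}[-1])$.
\item[(R2)] If $I$ is generated by a regular sequence, or $I=A$, then
$R^i\simeq I^i$ for $i\geq 0$, and $u$ is the inclusion.
\item[(R3)] $R$ commutes with filtered colimits. It takes a square of pairs to a
homotopy push-out square if the rings $A$ and the rings $A/I$ both form homotopy
push-out squares.
\end{enumerate}
By sheafification it applies to sheaves of ideals, and it is then computed on
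stalks.

\section{Proof of the main theorems}
\subsection{Descent}
An abstract blow-up square is a cartesian square of spaces
\[
\begin{CD}
Z'@>j>>X'\\
@VVV @VV\pi V\\
Z@>i>>X
\end{CD}
\]
in which $i$ is a closed embedding and $\pi$ is an isomorphism over $X-Z$. For a
space with an involution $\sigma$, let $G^\sigma$ be the Grothendieck group of
equivariant coherent sheaves.

\begin{proposition}\label{blowup}
For an abstract blow-up square, the sequence
\[
G(Z')\xrightarrow{(j_*,-\pi_*)}G(X')\oplus G(Z)\xrightarrow{\pi_*+i_*}G(X)\to0
\]
is exact. The same holds for $G^\sigma$ if the square is equivariant.
\end{proposition}

\begin{proof}
Let $Q$ be the cokernel of the first map. A \emph{lift} of a coherent sheaf $F$
on $X$ is a coherent sheaf $F'$ on $X'$ with a map $\phi:\pi^*F\to F'$ which is
an isomorphism outside $Z'$. Given a lift, put
\[
s(F)=\big([F'],\,-\chi_Z(\cone(F\to R\pi_*F'))\big)\in Q.
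\]
This pair differs from the one for the lift $\pi^*F$ by the image of
$[\coker\phi]-[\ker\phi]\in G(Z')$. So $s(F)$ does not depend on the lift.

An exact sequence $0\to F_1\to F\to F_2\to0$ has a compatible exact sequence of
lifts, namely $\ker(\pi^*F\to\pi^*F_2)$, $\pi^*F$ and $\pi^*F_2$. Thus $s$ is a
homomorphism $G(X)\to Q$. By construction it is a section of $Q\to G(X)$.

If $F$ is a sheaf on $Z$, then $0$ is a lift, and $s(F)=(0,[F])$. Every coherent
$F'$ on $X'$ is a lift of $\pi_*F'$. Hence $s$ is surjective, and so bijective.
The argument applies verbatim to equivariant sheaves.
\end{proof}

\begin{proposition}\label{colim}
For every space $X$, the map $\colim_{M\to X}G(M)\to G(X)$ is bijective.
\end{proposition}

\begin{proof}
Write $G'(X)$ for the colimit. The assertion is clear for manifolds, and we use
induction on $\dim X$. Neither side changes if $X$ is replaced by
$X_{\rm red}$, so let $X$ be reduced. Choose a resolution $X'\to X$ which is an
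isomorphism outside the singular locus $Z$. Then $Z$ and $Z'$ have smaller
dimension than $X$.

We claim that $G'(X')\oplus G'(Z)\to G'(X)$ is surjective. Let $M\to X$ be a map
from a connected manifold which does not factor through $Z$. There is a
composition $b:M'\to M$ of blow-ups with smooth centers such that $M'\to X$ lifts
to $X'$. Since $Rb_*\OO_{M'}=\OO_M$, the map $b_*:G(M')\to G(M)$ is surjective.
This proves the claim.

The sequence of Proposition \ref{blowup} for $G'$ is therefore a complex whose
last map is onto. It maps to the exact sequence for $G$, bijectively on the terms
belonging to $Z'$, $X'$ and $Z$. It follows that $G'(X)\to G(X)$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{bsw} and Proposition \ref{colim}, the maps $\ch(-)\td(T_M)$ have
a colimit $\tau:G(X)\to B(X)$. It satisfies 1 and 2. Uniqueness and 4 follow
from Lemma \ref{gen}. Property 3 can be checked on classes $g_*x$ with
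$x\in G(M)$. There it follows from the projection formula and the
multiplicativity of $\ch$.
\end{proof}

\subsection{Involutions}
We need a Lefschetz--Riemann--Roch theorem in Bott--Chern homology; compare
\cite{bfq} for algebraic varieties.

Let $W$ be a space with an involution $\sigma$. The fixed space $W^\sigma$ is
defined by the ideal $J$ generated by the anti-invariant functions on invariant
open sets. If $\sigma$ acts trivially, an equivariant sheaf splits into
eigensheaves $F^\pm$, and we put $\tr[F]=[F^+]-[F^-]$. For an equivariant vector
bundle $E$ on any $W$, we put $\ch_\sigma(E)=\ch(\tr(E|_{W^\sigma}))$.

\begin{theorem}\label{lef}
There are homomorphisms $\Lambda:G^\sigma(W)\to B(W^\sigma)$ such that
\begin{enumerate}
\item $\Lambda=\tau\circ\tr$ if $\sigma$ acts trivially;
\item $\Lambda(E\otimes F)=\ch_\sigma(E)\cap\Lambda(F)$ for equivariant vector
bundles $E$;
\item $\Lambda g_*=g_*\Lambda$ for every equivariant map $g$.
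\end{enumerate}
\end{theorem}

\begin{proof}
Call $W$ a \emph{reflection space} if $J$ is invertible. In that case let
$i:D=W^\sigma\to W$ be the inclusion, and let
$i^*[F]=\chi_D(\cone(J\otimes F\to F))\in G^\sigma(D)$. The involution acts on
the line bundle $J/J^2$ by $-1$. The operator $v=1+e^{c_1(J/J^2)}$ on $B(D)$ is
invertible, and we set
\[
\Lambda=v^{-1}\,\tau\tr i^*.
\]
For $F$ on $D$ we have $i^*i_*F=F-(J/J^2)\otimes F$. Hence
$\Lambda i_*=\tau\tr$.

For general $W$, let $\pi:\widetilde W\to W$ be the blow-up of $J$. Since
$\sigma$ acts on $J^m/J^{m+1}$ by $(-1)^m$, it acts trivially on the exceptional
divisor $D$. The ideal of $D$ is generated by anti-invariant functions, so
$D=\widetilde W^\sigma$ and $\widetilde W$ is a reflection space. The maps
$\pi_*\Lambda$ on $G^\sigma(\widetilde W)$ and $\tau\tr$ on $G^\sigma(W^\sigma)$
agree on $G^\sigma(D)$. By Proposition \ref{blowup} they define $\Lambda$ on
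$G^\sigma(W)$. Property 1 is clear, and 2 follows from Theorem \ref{main1}.

Call an equivariant map $g:W'\to W$ \emph{good} if it satisfies 3. Compositions
of good maps are good. If $h$ and $gh$ are good, then 3 holds for $g$ on the image
of $h_*$. The maps $\pi$ and $W^\sigma\to W$ are good by definition. Maps between
spaces with trivial action are good by Theorem \ref{main1}. It follows that 3
holds for any $g$ on classes coming from $W'^\sigma$. By Proposition
\ref{blowup}, it therefore suffices to prove that the composition of $g$ with
$\widetilde W'\to W'$ is good.

a) Closed embeddings are good. Indeed, the ideal of $W'^\sigma$ is then
$J\OO_{W'}$. So $\widetilde W'$ is closed in $\widetilde W$, and its exceptional
divisor is the pull-back of $D$. The two formulas for $\Lambda$ are compatible.

b) Maps to a space with trivial action are good. We may assume that the source
$W'$ is a reflection space, with fixed divisor $i:D\to W'$ and ideal $J$. The map
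factors through the quotient $q:W'\to W'/\sigma$, and it suffices to treat $q$.

The sheaf $L=(q_*\OO)^-$ is a line bundle and $q^*L\to J$ is an isomorphism. This
is clear where the action is free. At a fixed point, $J$ is generated by an
anti-invariant non-zero-divisor $z$, and the anti-invariant functions are the
products of $z$ with invariant ones. Since $\sigma$ acts on $L$ by $-1$,
\begin{align*}
(1+e^{c_1(L)})\,\tau\tr q_*F&=\tau\tr q_*(F-J\otimes F)\\
&=(qi)_*\tau\tr i^*F=(1+e^{c_1(L)})\,q_*\Lambda(F).
\end{align*}
The factor $1+e^{c_1(L)}$ is invertible, so $q$ is good.

c) Maps $g:W'\to W$ to a reflection space are good. Let $Y=g^{-1}(D)$, so that
$Y^\sigma=W'^\sigma$. For $F$ on $W'$ put
$y=\chi_Y(\cone(g^*J\otimes F\to F))\in G^\sigma(Y)$. By the projection formula,
$i^*g_*F=(g|_Y)_*y$. Using b) for $Y\to D$, then a) for $Y\to W'$, and then
property 2, we get
\[
v\,\Lambda(g_*F)=g_*\Lambda(y)=g_*\Lambda(F-g^*J\otimes F)=v\,g_*\Lambda(F).
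\]

d) Let $g$ be arbitrary. We may assume that $W'$ is a reflection space, so that
all maps to $W'$ are good by c). Put $Y=g^{-1}(W^\sigma)$, and let $W''$ be the
blow-up of $W'$ along $Y$. The map $Y\to W$ factors through $W^\sigma$, so it is
good by b). The map $W''\to W$ factors through $\widetilde W$, so it is good by
c). By Proposition \ref{blowup}, the images of $G^\sigma(Y)$ and $G^\sigma(W'')$
generate $G^\sigma(W')$. Hence $g$ is good.
\end{proof}

\subsection{Local complete intersections}
From now on $\sigma$ exchanges the factors of $W=X\times X$. Its fixed space is
the diagonal, so $\Lambda$ takes values in $B(X)$. The cotangent complex of $X$ is
$\LL_X=\LL_{\OO_X/\OO_W}[-1]$, by the transitivity triangle for
$X\to X\times X\to X$. One may also take this as its definition.

\begin{proposition}\label{diag}
Let $X$ be a local complete intersection, and let $\rho$ be the multiplicative
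class of $\LL_X$ belonging to $(1+e^x)^{-1}$. Then
\[
\Lambda(\OO_{X\times X})=\rho\cap\tau(\OO_X).
\]
\end{proposition}

\begin{proof}
Let $R=R(\OO_W,J)$, where $J$ is the ideal of the diagonal. By functoriality, its
homology sheaves $H_j(R^i)$ are equivariant $\OO_W$-modules. Away from the
diagonal, $R^i=\OO_W$ for all $i$.

\emph{The local model.} Locally, let $X$ be defined in an open subset $V$ of
$\C^m$ by a regular sequence $f=(f_1,\dots,f_c)$. Let $I$ be the ideal of the
diagonal of $V\times V$, and put $f^\pm=f(x)\pm f(y)$. With $c$ variables $a$ and
$c$ variables $b$, consider the square of pairs
\[
\begin{CD}
(\C[a,b],(b))@>{a\mapsto f^+,\ b\mapsto f^-}>>(\OO_{V\times V},I)\\
@VVV @VVV\\
(\C,0)@>>>(\OO_W,J).
\end{CD}
\]
The sequence $(f^+,f^-)$ is regular on $V\times V$, and $f^+$ restricts to the
regular sequence $2f$ on the diagonal. So (R3) applies. By (R2), the Rees
algebras of the left column are the polynomial rings $\C[a,b/u,u]$ and $\C[u]$.
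Hence $R$ is locally, and equivariantly, the Koszul complex over
$\bigoplus_{i\in\mathbb Z}I^i$ on the elements $f^+$ in degree $0$ and $f^-$ in
degree $1$. Here $I^i=\OO_{V\times V}$ for $i\le0$.

This has two consequences. First, $\mathcal R=\bigoplus_{i\ge0}H_0(R^i)$ is a
finitely presented graded $\OO_W$-algebra, locally a quotient of
$\bigoplus_{i\geq 0}I^i$. The sheaves $\bigoplus_{i\ge0}H_j(R^i)$ are coherent
graded $\mathcal R$-modules, and they vanish for large $j$. Second, $\sigma$ acts
by $(-1)^i$ on the degree $i$ part of the Koszul complex modulo $u$. So it acts by
$(-1)^i$ on the homology of $\cone(R^{i+1}\to R^i)=\Sym^i\LL_X$.

\emph{The generating series.} Put
\[
\beta_i=\Lambda\Big(\sum_j(-1)^j[H_j(R^i)]\Big),\qquad
\beta(t)=\sum_{i\ge0}\beta_it^i.
\]
Then $\beta_0=\Lambda(\OO_W)$. By Theorems \ref{lef} and \ref{main1},
\[
\beta_i-\beta_{i+1}=(-1)^i\ch(\Sym^i\LL_X)\cap\tau(\OO_X).
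\]
Let $\rho_t$ be the multiplicative class of $\LL_X$ belonging to
$(1+te^x)^{-1}$. Multiplying by $t^{i+1}$, summing, and using Lemma \ref{sym}, we
obtain
\begin{equation}\label{series}
\beta_0-(1-t)\beta(t)=t\,\rho_t\cap\tau(\OO_X)
\end{equation}
in $B(X)[[t]]$. The right side lies in $B(X)\otimes_\R\R[t,(1+t)^{-1}]$. It
suffices to show that $\beta(t)$ does too, for then we may put $t=1$ in
\eqref{series}.

Let $p:Y\to W$ be the analytic Proj of $\mathcal R$. The graded modules
$\bigoplus_iH_j(R^i)$ define equivariant coherent sheaves $\mathcal H_j$ on $Y$.
By the relative Serre theorems and compactness,
$Rp_*\mathcal H_j(i)=H_j(R^i)$ for all large $i$. The fixed space $Y^\sigma$ lies
over the diagonal, where $\mathcal R_1$ is locally a quotient of $I/I^2$. Hence
$\sigma$ acts by $-1$ on $\OO(1)|_{Y^\sigma}$. For large $i$, Theorem \ref{lef}
gives
\[
\beta_i=(-1)^i\,p_*\Big(e^{i\,c_1(\OO(1))}\cap\sum_j(-1)^j\Lambda(\mathcal H_j)\Big).
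\]
This is $(-1)^i$ times a polynomial in $i$ with coefficients in $B(X)$. So
$\beta(t)$ has the required form.
\end{proof}

Let $S$ be the automorphism of $B(X)$ which is multiplication by $2^{-p}$ on
$B_p(X)$. It commutes with push-forward, and
$S(c\cap\alpha)=\psi^2(c)\cap S\alpha$ for characteristic classes $c$. If $X$ is a
local complete intersection of pure dimension $n$, then $\LL_X$ has rank $n$.
The identity $e^{2x}-1=(e^x-1)(e^x+1)$ therefore gives
\begin{equation}\label{todd}
\psi^2\td(T_X)=2^n\rho\,\td(T_X).
\end{equation}

\begin{proposition}\label{adams}
For every coherent sheaf $F$ on any space $X$,
\[
\Lambda(F\boxtimes F)=S\tau(F).
\]
\end{proposition}

\begin{proof}
Put $\Psi(F)=\Lambda(F\boxtimes F)$. Twisting an equivariant sheaf by the sign
character changes the sign of $\Lambda$. A sheaf of the form
$F'\oplus\sigma^*F'$, with $\sigma$ exchanging the summands, is isomorphic to its
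twist. So $\Lambda$ vanishes on it.

The external product is exact. Given $0\to F_1\to F\to F_2\to0$, the sheaf
$F\boxtimes F$ thus has an equivariant filtration with graded pieces
\[
F_1\boxtimes F_1,\qquad(F_1\boxtimes F_2)\oplus(F_2\boxtimes F_1),\qquad
F_2\boxtimes F_2.
\]
The middle piece does not contribute, so $\Psi$ is a homomorphism on $G(X)$.

For a map $f$, the K\"unneth formula gives
\[
R^m(f\times f)_*(F\boxtimes F)=\bigoplus_{i+j=m}R^if_*F\boxtimes R^jf_*F.
\]
The terms with $i\ne j$ are exchanged in pairs. On the term with $i=j$, the
involution is $(-1)^i$ times the exchange of factors. By Theorem \ref{lef},
$f_*\Psi(F)=\sum(-1)^i\Psi(R^if_*F)$.

Thus $\Psi$ and $S\tau$ both commute with push-forward. By Lemma \ref{gen} it
remains to compare them on a vector bundle $E$ on a connected manifold $M$ of
dimension $n$. Here
$\ch_\sigma(E\boxtimes E)=\ch(\Sym^2E)-\ch(\wedge^2E)=\psi^2\ch(E)$. By
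Proposition \ref{diag} for $M$ and by \eqref{todd},
\[
\Psi(E)=\psi^2\ch(E)\,\rho\,\td(T_M)=2^{-n}\psi^2\big(\ch(E)\td(T_M)\big)
=S\tau(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $n=\dim X$. Propositions \ref{diag} and \ref{adams} give
$S\tau(\OO_X)=\rho\cap\tau(\OO_X)$. Put $z=\td(T_X)^{-1}\cap\tau(\OO_X)$. By
\eqref{todd},
\[
Sz=\big(2^n\rho\,\td(T_X)\big)^{-1}\rho\cap\tau(\OO_X)=2^{-n}z.
\]
Hence $z$ lies in $B_n(X)$. By property 4 of Theorem \ref{main1}, its component
of dimension $n$ is $[X]$. So $z=[X]$.
\end{proof}

\section{Applications}
\subsection{Direct images}
\begin{proof}[Proof of Corollary \ref{grr}]
On the manifold $Y$ we have $\tau=\ch(-)\td(T_Y)$ by construction. By Theorems
\ref{main1} and \ref{main2},
\[
\ch(Rf_*P)\td(T_Y)=f_*\tau(P)=f_*\big(\ch(P)\td(T_X)\cap[X]\big).
\]
It remains to insert $[X]=\sum m_ag_{a*}(1)$.
\end{proof}

If $Y$ is a point, this is the Hirzebruch--Riemann--Roch formula for an arbitrary
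compact local complete intersection:
\[
\chi(X,P)=\sum_am_a\int_{M_a}\ch(Lg_a^*P)\cdot g_a^*\td(T_X).
\]

\subsection{The topological Todd class}
Composing Levy's transformation \cite{levy} with the homological Chern character
gives homomorphisms $\tau^{\rm top}:G(X)\to H_*(X,\R)$. They commute with
push-forward and send a vector bundle $E$ on a manifold $M$ to
$\ch(E)\td(T_M)\cap[M]$. By Lemma \ref{gen}, $\tau^{\rm top}$ is the image of
$\tau$ under \eqref{real}. Thus Theorem \ref{main1} lifts Levy's classes
canonically to Bott--Chern homology, and Theorem \ref{main2} computes
$\tau^{\rm top}(\OO_X)$ for every compact local complete intersection.

\end{document}
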